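\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem*{untheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\Nm}{\mathrm N}
\newcommand{\hF}{h_{\mathrm{Fal}}}
\DeclareMathOperator{\Tam}{Tam}
\DeclareMathOperator{\rad}{rad}
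\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Tamagawa products of elliptic curves over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the product of the Tamagawa numbers of an elliptic curve over a totally real field $F$ is $O_F(N^\kappa)$, where $N$ is the norm of the conductor and $\kappa$ is an absolute constant. The same bound holds for the product of the exponents of the minimal discriminant, and no hypothesis is made on the curve. Bounds of this kind were obtained by Pasten over $\Q$, under restrictions on additive reduction. The main step is to show that the Jacquet--Langlands correspondence between totally definite quaternion algebras changes the height of a newform by $O(\log N)$.
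\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite{Pas24}, Pasten used Shimura curves to control all the exponents of the minimal discriminant of an elliptic curve at once. Let $E$ be an elliptic curve over a number field $F$, with minimal discriminant $\Delta_E$ and conductor $\fn_E$ of norm $N_E$. Let $\Tam(E)=\prod_v[E(F_v):E^0(F_v)]$ be the product over finite places which occurs in the Birch and Swinnerton-Dyer formula.

\begin{untheorem}[Pasten \cite{Pas24}]
For semistable elliptic curves $E/\Q$, and for coprime positive integers with $a+b=c$, one has
\[
\prod_{p\mid N_E}v_p(\Delta_E)\ll_\epsilon N_E^{11/2+\epsilon},\qquad
\prod_{p\mid abc}v_p(abc)\ll_\epsilon\rad(abc)^{8/3+\epsilon}.
\]
\end{untheorem}

In particular $\Tam(E)\ll_\epsilon N_E^{11/2+\epsilon}$. For this last bound Pasten also allows additive reduction in a fixed finite set of primes, provided that $E$ has two multiplicative primes.

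A folklore conjecture predicts that $\Tam(E)\ll_{F,\epsilon}N_E^\epsilon$. As observed by de Weger \cite{dW98} and Hindry \cite{Hin07}, it would follow from Szpiro's conjecture. Its polynomial form is the following statement.
\begin{equation*}\tag{\textbf{T}}\label{T}
\text{There is a $\kappa$ such that $\Tam(E)\ll_F N_E^{\kappa}$ for all elliptic curves $E/F$.}
\end{equation*}
The known exponential versions of Szpiro's conjecture, such as $\log|\Delta_E|\ll N_E\log\log N_E$ over $\Q$ \cite{Pas26}, bound each exponent by a power of $N_E$. They do not give \eqref{T}, because the number of exponents is unbounded. The same applies to the height bounds over totally real fields in \cite{Pas24}. The product bound of that paper relies on $q$-expansions on $X_0(N)$, whereas all Shimura curves over a field $F\neq\Q$ are compact. To our knowledge, \eqref{T} was not known over any field $F\ne\Q$, even for semistable curves.

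We prove \eqref{T} over every totally real field.

\begin{maintheorem}\label{thmA}
There is an absolute constant $\kappa$ such that, for every totally real field $F$ and every elliptic curve $E/F$,
\[
\Tam(E)\ll_F N_E^\kappa\qquad\text{and}\qquad\prod_{v\mid\fn_E}v(\Delta_E)\ll_F N_E^\kappa .
\]
\end{maintheorem}

For $x\in F\setminus\{0,1\}$ put $m_v(x)=\max(|v(x)|,|v(1-x)|)$. Let $\rad(x)$ be the product of the norms of the finite places with $m_v(x)>0$.

\begin{maincorollary}\label{corB}
There is an absolute constant $\kappa$ such that, for every totally real field $F$ and every $x\in F\setminus\{0,1\}$, we have $\prod_{m_v(x)>0}m_v(x)\ll_F\rad(x)^\kappa$.
\end{maincorollary}

The main ingredient is a statement about the Jacquet--Langlands correspondence. Suppose that $[F:\Q]$ is even. Let $\pi$ be a cuspidal automorphic representation of $\PGL_2$ over $F$, of parallel weight two and conductor $\fn$. Call a set $D$ of finite places \emph{admissible} if $|D|$ is even and each $v\in D$ divides $\fn$ exactly once. Then $\pi$ transfers to the totally definite quaternion algebra whose finite ramification set is $D$. The newform $\phi_D$ of this transfer is a function on a finite set. Its values define an algebraic point of a projective space, whose absolute logarithmic Weil height we denote by $h(\phi_D)$.

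\begin{maintheorem}\label{thmC}
There is an absolute constant $\kappa$ such that, for all $F$ and $\pi$ as above and all admissible sets $D,D'$,
\[
|h(\phi_D)-h(\phi_{D'})|\le\kappa\log\Nm\fn+O_F(1).
\]
\end{maintheorem}

\begin{remark}
We do not prove the conjectural bound $N_E^\epsilon$. We have not optimized $\kappa$, and Pasten's exponents are much better where they apply. The implied constants in Theorem \ref{thmA} and Corollary \ref{corB} are ineffective, since Faltings' theorem is used to discard finitely many $j$-invariants.
\end{remark}

\begin{example}
Let $\Phi\in\Z[X,Y]$ be a separable binary form of degree at least three with only real roots, and let $F$ be its splitting field. Any three of its linear factors satisfy a relation $\alpha\ell_1+\beta\ell_2=\ell_3$. For coprime $a,b$ with $\Phi(a,b)\ne0$, apply Corollary \ref{corB} to all the numbers $\alpha\ell_1(a,b)/\ell_3(a,b)$. At each place $v$, at most one factor $\ell_i(a,b)$ has valuation above a constant which depends only on $\Phi$ and $v$, and which is zero for almost all $v$. Hence the number of divisors of the integer $\Phi(a,b)$ is bounded by a power of its radical, with constants depending only on $\Phi$.
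\end{example}

\subsection*{Strategy of the proof}
As in \cite{Pas24}, we express the product of the exponents as a ratio of two large quantities, and bound the ratio without bounding either of them. For us the two quantities are the squared norms of the primitive integral forms $\phi_\emptyset$ and $\phi_S$, where $S$ is the set of multiplicative places.

The relation between this ratio and the exponents goes back to Ribet and Takahashi \cite{RT97,Tak01}. Over totally real fields, Moakher \cite{Moa24} proves an exact formula of this type at primes where the residual representation has large image, under local hypotheses. We need all primes at once, but can afford a polynomial loss. Section \ref{s5} proves the required inequality.

To bound the ratio, we use the theta correspondence of Ichino and Prasanna \cite{IP21} for three quaternion algebras whose product is trivial in the Brauer group. Two of them are our definite algebras, and the third is totally indefinite. Fixing the third variable turns the theta kernel into a matrix which sends $\phi_S$ to a multiple of $\phi_\emptyset$ (Section \ref{s2}). If the third variable is a CM point, the entries of this matrix are theta constants of mutually isogenous CM abelian varieties. The height of the matrix is then controlled by a Faltings height, which we can make $O(\log N)$ (Sections \ref{s3} and \ref{s4}).

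CM values of theta functions have been used to study the integrality of theta lifts by Finis \cite{Fin06} and Prasanna \cite{Pra06}, among others. The use of the averaged Colmez formula to produce points of small height is taken from \cite{Pas24}.

\subsection*{Notation}
\begin{enumerate}
\item $F$ is a totally real field of degree $d$, with ad\`eles $\A$ and finite ad\`eles $\A_f$. A hat denotes $\otimes\widehat\Z$. The norm of a finite place $v$ is $q_v$.
\item Constants implied by $\ll$ and $O(\cdot)$ depend only on $F$. The letter $\kappa$ denotes an absolute constant, which may change from one occurrence to the next.
\item For a quaternion algebra $B$, we write $b\mapsto\bar b$ for its main involution, $\nu$ for its reduced norm and $B^1$ for its norm one group. We put $[B^1]=B^1(F)\backslash B^1(\A)$.
\item $h$ is the absolute logarithmic projective height of a finite family of numbers with algebraic ratios, and $\hF$ is the stable Faltings height.
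\item We use freely that every residue class modulo a nonzero ideal $\mathfrak a\subset\OO_F$ contains a totally positive element of norm $\ll\Nm\mathfrak a$.
\end{enumerate}

\section{Quaternionic forms and the theta kernel}\label{s2}

\subsection{Setting}\label{setting}
Until the end of Section \ref{s4}, $d$ is even, $\pi$ and $\fn$ are as in Theorem \ref{thmC}, and $N=\Nm\fn$. For admissible $D$, let $B_D$ be the corresponding totally definite algebra, and let $R_D\subset B_D$ be an Eichler order of reduced discriminant $\fn$. Put
\[
X_D=B_D^\times\backslash\widehat B_D^\times/\widehat F^\times\widehat R_D^\times,\qquad
e_x=\#\big((B_D^\times\cap x\widehat F^\times\widehat R_D^\times x^{-1})/F^\times\big).
\]
The functions on $X_D$ with the Hecke eigenvalues of $\pi$ form a line, spanned by a real valued function $\phi_D$. Its height does not depend on $R_D$, since all choices are ad\`elically conjugate.

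Finite subgroups of $B_D^\times/F^\times$ have order $O(1)$, because they embed in $\SO(3)$ and an element of order $m$ forces $\cos(2\pi/m)\in F$. Hence $e_x\ll1$, and Eichler's mass formula gives, for all $g\in\widehat B_D^\times$,
\begin{equation}\label{mass}
\#X_D\ll N^2,\qquad
\#\,B_D^1\backslash\widehat B_D^1/(\widehat B_D^1\cap g\widehat R_D^\times g^{-1})\ll N^2 .
\end{equation}

It suffices to prove Theorem \ref{thmC} for $D=\emptyset$ and $D'=S$, where $S$ is a nonempty admissible set. Put $B_1=B_\emptyset$, $B_2=B_S$, $\phi_1=\phi_\emptyset$ and $\phi_2=\phi_S$. Let $B_3$ be the totally indefinite quaternion algebra ramified exactly at $S$. All three are division algebras, and
\[
B_1\otimes_FB_2\cong M_2(B_3),\qquad B_1\otimes_FB_2\otimes_FB_3\cong M_8(F).
\]
Write $\pi_i$ for the transfer of $\pi$ to $B_i^\times$. We also fix a CM quadratic extension $K\subset B_3$ of $F$, to be specified in Section \ref{s4}.

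\subsection{The theta correspondence}
Let $W$ be the simple module of $B_1\otimes B_2\otimes B_3$. It has dimension $8$. It carries a symplectic form $\langle\,,\rangle$, unique up to a scalar, for which the adjoint of $b\in B_i$ is $\bar b$. The group
\[
G=\{(b_1,b_2,b_3)\in B_1^\times\times B_2^\times\times B_3^\times:\ \nu(b_1)\nu(b_2)\nu(b_3)=1\}
\]
maps to $\Sp(W)$. The torus $Z$ of triples of scalars with product $1$ lies in the kernel. After scaling the form, we may take the additive character in the next theorem to be $\psi=\psi_\Q\circ\Tr_{F/\Q}$, with $\psi_\Q$ the standard character.

\begin{theorem}[{Ichino--Prasanna \cite[Theorem 1 and Chapter 4]{IP21}}]\label{IP}
The map $G(\A)\to\Sp(W)(\A)$ lifts, place by place, to the metaplectic $\C^1$-extension, in such a way that the resulting Weil representation $\omega=\otimes_v\omega_v$ has the following properties.
\begin{enumerate}
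\item The theta functions $\Theta_\varphi$, $\varphi\in\omega$, are left $G(F)$-invariant.
\item Let $\sigma$ be a cuspidal automorphic representation of $\PGL_2(\A)$ with a transfer $\sigma_i$ to each $B_i^\times$. Then $\sigma_1\boxtimes\sigma_2$ is generated by the functions
\[
(g_1,g_2)\longmapsto\int_{[B_3^1]}\Theta_\varphi(g_1,g_2,bg_3)f_3(bg_3)\,db\qquad(\varphi\in\omega,\ f_3\in\sigma_3),
\]
where $g_3$ is any element such that $(g_1,g_2,g_3)\in G(\A)$.
\end{enumerate}
\end{theorem}

In \cite{IP21}, $B_3$ is called $B$, and $W$ is presented as the tensor product of a skew-hermitian plane and a hermitian line over $B$. Their connected similitude groups are $(B_1^\times\times B_2^\times)/F^\times$ and $B^\times$. All our representations have trivial central character, so conventions about duals play no role.

The group $Z(\A)$ acts in $\omega$ by scalars, and (2) applied to $\pi$ shows that these scalars are trivial. So we may define the $G(\A)$-invariant form
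\[
P(\varphi;f_1,f_2,f_3)=\int_{Z(\A)G(F)\backslash G(\A)}\Theta_\varphi(g)f_1(g_1)f_2(g_2)f_3(g_3)\,dg,
\]
an integral over a compact space. By Theorem \ref{IP}, it is nonzero on $\omega\otimes\pi_1\otimes\pi_2\otimes\pi_3$. Our next task is to find an explicit $\varphi$ on which it does not vanish.

\subsection{Local models}
\subsubsection{Finite places}
Let $v$ be finite, and identify $B_{2,v}$ and $B_{3,v}$ with one algebra $B$. Since $B_{1,v}\cong M_2(F_v)$, we have $W_v\cong F_v^2\otimes B$, where $(b_2,b_3)$ acts on $B$ by $x\mapsto b_2x\bar b_3$. By a choice of basis of $F_v^2$, we identify $\psi_v\circ\langle\,,\rangle$ with $\psi^0\circ(\det\otimes\tr(x\bar y))$, where $\psi^0$ has conductor $\OO_{F_v}$.

The Weil representation of $G(F_v)$ used in Shimizu's correspondence \cite{Shi72} acts on the Schwartz space $\mathcal S(B)$ as follows. With $\mu=\nu(b_2b_3)$,
\begin{align*}
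\omega^{\rm Sh}\big(\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right),1,1\big)\varphi(x)&=\psi^0(t\nu(x))\varphi(x),\\
\omega^{\rm Sh}\big(\left(\begin{smallmatrix}\mu^{-1}&0\\0&1\end{smallmatrix}\right),b_2,b_3\big)\varphi(x)&=|\mu|^{-1}\varphi(b_2^{-1}x\bar b_3^{-1}),
\end{align*}
and the Weyl element acts by the Fourier transform up to sign. This representation is trivial on $Z(F_v)$. We recall the local correspondence (\cite{Shi72}, see also \cite{GT11}). Let $\tau_1,\tau_2,\tau_3$ be irreducible with trivial central characters, with $\tau_1$ generic. If $\omega^{\rm Sh}\otimes\tau_1\otimes\tau_2\otimes\tau_3$ has a nonzero invariant form, then both $\tau_2$ and $\tau_3$ are the Jacquet--Langlands transfer of $\tau_1$.

\begin{lemma}\label{splitting}
Every character of $G(F_v)$ is trivial on $\prod_iB^1_{i,v}$. Moreover $\omega_v=\omega^{\rm Sh}$.
\end{lemma}

\begin{proof}
The group $\SL_2(F_v)$ is perfect. If $t,t'$ are diagonal, the commutator of $(t,b,1)$ and $(t',b',1)$ is $(1,[b,b'],1)$, and similarly in the third factor. As $[B^\times,B^\times]=B^1$, the first assertion follows.

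Both $\omega_v$ and $\omega^{\rm Sh}$ come from lifts of the same map to $\Sp(W_v)$, so they differ by a character $\xi_2(\nu(b_2))\xi_3(\nu(b_3))$. The $\xi_i$ are quadratic, since both representations are trivial on $Z(F_v)$. Apply Theorem \ref{IP} to any $\sigma$ of parallel weight two which is a twist of the Steinberg representation at each place of $S\cup\{v\}$. The local correspondence gives $\sigma_v\cong\sigma_v\otimes\xi_2\cong\sigma_v\otimes\xi_3$. A Steinberg representation has no nontrivial self-twist, so $\xi_2=\xi_3=1$.
\end{proof}

Let $R\subset B$ be an Eichler order of reduced discriminant $\fn_v$, with dual $R^\vee$ under $\tr(x\bar y)$. Let $R_{1,v}$ be the standard Eichler order of level $\fn_v$ in $M_2(F_v)$, and put
\[
R_{2,v}=R_{3,v}=R,\qquad\varphi^0_v=\mathbf 1_R,\qquad\Lambda_v=R\oplus R^\vee\subset W_v .
\]
We have $\fn_vR^\vee\subset R\subset R^\vee$ and $\nu(R^\vee)\subset\fn_v^{-1}$. Thus $\Lambda_v$ is a self-dual lattice stable under the three orders, and the formulas above show that $\varphi_v^0$ is fixed by $G(F_v)\cap\prod_iR_{i,v}^\times$. The Heisenberg operators attached to elements of $\Lambda_v$ act on $\varphi_v^0$ by signs.

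For almost all $v$ we make these choices compatibly with fixed global lattices and maximal orders. They then define Eichler orders $R_i\subset B_i$ and a lattice $\Lambda\subset W$, which is self-dual for $\Tr_{F/\Q}\langle\,,\rangle$.

\begin{lemma}\label{testvector}
Let $\ell$ be a nonzero $G(F_v)$-invariant form on $\omega_v\otimes\pi_{1,v}\otimes\pi_{2,v}\otimes\pi_{3,v}$. Let $e$ span the $R^\times$-fixed line of $\tau=\pi_{2,v}=\pi_{3,v}$. Then $\ell(\varphi^0_v,\,\cdot\,,e,e)\ne0$.
\end{lemma}

\begin{proof}
View $\ell$ as a map $\mathcal S(B)\otimes\tau\otimes\tau\to\pi_{1,v}^\vee$. It is onto, because $G(F_v)$ surjects onto $\GL_2(F_v)$. Its composite $\ell'$ with a $\psi^0$-Whittaker functional is therefore nonzero. By the formula for the unipotent action, $\ell'$ factors through the restriction $\mathcal S(B)\to\mathcal S(B^1)$. Invariance under the elements $(1,b,1)$, $b\in B^1$, gives
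\[
\ell'(\varphi,e_2,e_3)=\int_{B^1}\varphi(x)\,\beta(\tau(x^{-1})e_2,e_3)\,dx
\]
for a unique bilinear form $\beta\ne0$ on $\tau$. Invariance under the elements $(1,b,\bar b^{-1})$, $b\in B^\times$, shows that $\beta$ is $B^\times$-invariant. So $\beta$ is nondegenerate on $\tau$, and hence on its $R^\times$-fixed line. We conclude that $\ell'(\mathbf 1_R,e,e)=\mathrm{vol}(R\cap B^1)\,\beta(e,e)\ne0$.
\end{proof}

\subsubsection{Infinite places}\label{arch}
Let $v$ be infinite. Now $B_{3,v}$ is the split algebra, and $W_v\cong\R^2\otimes\HH$. Choose the basis of $\R^2$ so that $K_v^\times=\R^\times\SO(2)$. The group $G(F_v)$ is generated by $Z(F_v)$ and the perfect group $\HH^1\times\HH^1\times\SL_2(\R)$, so $\omega_v$ is the usual representation on $\mathcal S(\HH)$.

Let $\varphi_v^0$ be the Gaussian. It is fixed by $\HH^1\times\HH^1$, and it is an extreme weight vector, of weight $\pm2$, in a discrete series representation of $\SL_2(\R)$. This representation is dense in the space of $\HH^1\times\HH^1$-invariant (that is, radial) functions.

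Let $\mathbf i\in K\otimes\R$ be the square root of $-1$ for which $\Tr_{F/\Q}\langle\,,\rangle$ is a Riemann form on $(W\otimes\R,\mathbf i)$. Then $\varphi^0_\infty$ is the vacuum vector of this complex structure.

\subsection{Action of the kernel on newforms}
Put $\varphi^0=\otimes_v\varphi^0_v$ and $\Theta=\Theta_{\varphi^0}$. Let $f$ span the line of vectors of $\pi_3$ which are fixed by $\widehat R_3^\times$ and have the same weights as $\varphi^0_\infty$.

\begin{proposition}\label{kernel}
There are constants $a_1,a_2\in\C^\times$ such that, for all $(g_1,g_2,g_3)\in G(\A)$,
\begin{align*}
\int_{[B_2^1]}\Theta(g_1,bg_2,g_3)\phi_2(bg_2)\,db&=a_1\,\phi_1(g_1)f(g_3),\\
\int_{[B_1^1]}\Theta(bg_1,g_2,g_3)\phi_1(bg_1)\,db&=a_2\,\phi_2(g_2)f(g_3).
\end{align*}
\end{proposition}

\begin{proof}
The first integral is a function $I(g_1,g_3)$, defined when $\nu(g_3)$ is totally positive at infinity. It is invariant under the centres. By the Hasse--Schilling norm theorem, it is left invariant under $B_1^\times$ and under the elements of $B_3^\times$ of totally positive norm. Since $\nu(B_3^\times)=F^\times$, it extends to a smooth function on the compact automorphic quotient of $PB_1^\times\times PB_3^\times$.

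Suppose that $I$ pairs nontrivially with $f_1\otimes f_3$ in an irreducible automorphic representation $\sigma_1'\boxtimes\sigma_3$. By \S\ref{arch}, $\sigma_3$ is the discrete series of weight two at infinity. So it comes from a cuspidal $\sigma$ which transfers to $B_1^\times$ and $B_2^\times$. The pairing is $P(\varphi^0;f_1,\phi_2,f_3)$, up to a positive constant. Integrating over $[B_3^1]$ first and using Theorem \ref{IP}, we get $\sigma=\pi$ and $\sigma_1'=\pi_1$. Thus $I\in\pi_1\boxtimes\pi_3$.

As $\nu(\widehat R_2^\times)=\widehat\OO_F^\times$, the function $I$ is fixed by $\widehat R_1^\times\times\widehat R_3^\times$. It is also fixed by $B_{1,\infty}^\times$ and has the weights of $f$. Hence $I=a_1\phi_1\otimes f$ for some $a_1\in\C$. The second identity follows in the same way.

To see that $a_1\ne0$, choose a pure tensor with $P(\varphi;f_1,f_2,f_3)\neq0$ and $f_i\in\pi_i$. The pair $(\varphi,f_2)$ differs from $(\varphi^0,\phi_2)$ at finitely many places. We correct these one at a time, changing $f_1$ and $f_3$ as needed to keep $P$ nonzero. At a finite place this is Lemma \ref{testvector}. At an infinite place, $\pi_{1,v}$ and $\pi_{2,v}$ are trivial, so we may average $\varphi_v$ over $\HH^1\times\HH^1$ and apply the density statement of \S\ref{arch}. In the end $P(\varphi^0;\cdot,\phi_2,\cdot)\ne0$, so $a_1\ne0$. Then $P(\varphi^0;\phi_1,\phi_2,\bar f)\ne0$, which gives $a_2\ne0$.
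\end{proof}

\section{Facts on abelian varieties with complex multiplication}\label{s3}

This section supplies the two inputs needed to estimate the values of $\Theta$: the basic properties of theta constants, and a field $K$ of small Faltings height.

\subsection{Theta constants}
Let $A=\C^n/(\Z^n+\tau\Z^n)$ be a principally polarized abelian variety, with Hodge line $\underline\omega_A=H^0(A,\Omega^n)$. For $m\in\{0,\frac12\}^{2n}$ let $\theta_m(\tau)$ be the theta constant of characteristic $m$, and put
\[
s_m(A)=\theta_m(\tau)^8\big((2\pi i)^n dz_1\wedge\dots\wedge dz_n\big)^{\otimes4}\in\underline\omega_A^{\otimes4}.
\]
By the theta transformation formula, a change of symplectic basis only permutes the $s_m(A)$. We write $\|\cdot\|$ for the Faltings metric, and $|\lambda|$ for the length of $\lambda\in H_1(A,\Z)$ in the metric of the polarization.

\begin{lemma}\label{thetaconst}
\begin{enumerate}
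\item If $A$ has complex multiplication, then the $s_m(A)$ are defined over $\overline\Q$ and are integral on the abelian scheme extending $A$ over $\overline\Z$. An automorphism $\iota$ of $\overline\Q$ carries the set $\{s_m(A)\}$ to $\{s_m(A^\iota)\}$.
\item If $|\lambda|\ge\rho$ for all nonzero $\lambda\in H_1(A,\Z)$, then $\|s_m(A)\|^{1/4}\le C_n(1+\rho^{-1})^{2n}$, where $C_n$ depends only on $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
The elementary symmetric functions of the $\theta_m^8$ are Siegel modular forms of level one with Fourier coefficients in $\Z$. By the $q$-expansion principle \cite[Chapter V]{FC90}, they are sections of powers of the Hodge bundle on the moduli stack over $\Z$. The $s_m(A)$ are the roots of the monic polynomial formed from their values at $A$. Since $A$ has potentially good reduction everywhere, this gives (1).

Let $Y=\operatorname{Im}\tau$. Up to a constant, $\|s_m(A)\|^{1/4}$ is $\det(2Y)^{1/2}|\theta_m(\tau)|^2$. Write $|\theta_m|^2$ as a double sum, fix the difference of the two indices, and apply Poisson summation to the remaining variable. This gives
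\[
\det(2Y)^{1/2}|\theta_m(\tau)|^2\le\sum_{\lambda\in H_1(A,\Z)}e^{-\pi|\lambda|^2/2}.
\]
A ball of radius $r$ contains at most $(1+2r/\rho)^{2n}$ lattice points, and (2) follows.
\end{proof}

\subsection{A CM field of small height}
Let $K/F$ be a CM extension with quadratic character $\eta$. Let $\mathcal L(s)=\mathcal L(1-s)$ be the completed $L$-function of $\eta$, including the factor $(d_F\Nm d_{K/F})^{s/2}$. The Faltings height of an abelian variety with complex multiplication by $\OO_K$ depends only on its CM type \cite{Col93}. The averaged Colmez formula \cite{AGHM18,YZ18} states that the mean of these heights over the $2^d$ types is
\begin{equation}\label{colmez}
-\frac12\frac{L'}{L}(0,\eta)-\frac14\log(d_F\Nm d_{K/F})+O(1)=\frac12\frac{\mathcal L'}{\mathcal L}(1)+O(1).
\end{equation}
As in \cite{BM18}, we obtain individual heights by arranging that all the types are Galois conjugate.

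\begin{lemma}\label{cmfield}
There is a CM extension $K/F$ which embeds in $B_3$, and such that $\hF(A)\le\kappa\log N+O(1)$ for every $d$-dimensional abelian variety $A$ with complex multiplication by $\OO_K$.
\end{lemma}

\begin{proof}
Fix an odd prime $r$ which splits completely in $F$, and two distinct places $\fr_1,\fr_2$ above it. For $i=1,2$ choose a totally positive $\delta_i\in\OO_F$, of norm $\ll N^2$, such that
\begin{itemize}
\item $\delta_i$ has valuation one at $\fr_i$ and at the places of $S$ not above $r$;
\item $-\delta_i$ is a nonsquare unit at the other places above $r$.
\end{itemize}
The fields $K_i=F(\sqrt{-\delta_i})$ are distinct. They are nonsplit at $S$, so they embed in $B_3$.

An inertia group at $r$ exchanges one conjugate pair of embeddings of $K_i$ and fixes the other embeddings. The Galois group of $\Q$ permutes the pairs transitively, so it can exchange any one pair, and it is transitive on CM types. Thus, for $K=K_i$, every type has height \eqref{colmez}.

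Let $M=K_1K_2$ and $\varepsilon=(4\log|d_M|)^{-1}$, so that $\varepsilon^{-1}\le\kappa\log N+O(1)$. By \cite[Lemma 3]{Sta74}, $\zeta_M$ has at most one zero, counted with multiplicity, in $|s-1|\le\varepsilon$. Since $\zeta_M=\zeta_FL(\eta_1)L(\eta_2)L(\eta_1\eta_2)$, one of the $L(s,\eta_i)$ has no zero there. Let $K$ be the corresponding field.

For real $s\ge1$, Hadamard's factorization gives $(\mathcal L'/\mathcal L)(s)=\sum_\rho\operatorname{Re}(s-\rho)^{-1}$, summed over the zeros of $\mathcal L$. Each zero satisfies $|1+\varepsilon-\rho|\le2|1-\rho|$. Comparing the sums term by term,
\[
\frac{\mathcal L'}{\mathcal L}(1)\le4\frac{\mathcal L'}{\mathcal L}(1+\varepsilon)\le2\log\Nm d_{K/F}-4\frac{\zeta_F'}{\zeta_F}(1+\varepsilon)+O(1).
\]
As $-(\zeta_F'/\zeta_F)(1+\varepsilon)=\varepsilon^{-1}+O(1)$, the lemma follows.
\end{proof}

\section{Comparison of heights}\label{s4}

We now prove Theorem \ref{thmC}. Take for $K$ the field of Lemma \ref{cmfield}. For $g\in G(\A_f)$ put
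\[
\Lambda_g=W\cap g\widehat\Lambda,\qquad A_g=(W\otimes\R,\mathbf i)/\Lambda_g .
\]
This is a principally polarized abelian variety of dimension $n=4d$. The orders $B_i\cap g_i\widehat R_ig_i^{-1}$ preserve $\Lambda_g$. For $i=1,2$ they commute with $\mathbf i$, so they act on $A_g$, and the Rosati involution induces the main involution on them.

\subsection{A CM point at which $f$ does not vanish}
The next argument is a form of the equidistribution of Hecke points (compare \cite{COU01}).

\begin{proposition}\label{cmpoint}
There is a $g_3\in\widehat B_3^\times$ with $f(g_3)\ne0$ and the following property. For every $g\in G(\A_f)$ with third component $g_3$, the variety $A_g$ has complex multiplication and $\hF(A_g)\le\kappa\log N+O(1)$.
\end{proposition}

\begin{proof}
Let $\mathcal Y=B_3^\times\A^\times\backslash B_3^\times(\A)/\widehat R_3^\times$. A fixed Haar measure on $\PGL_2(\R)^d$ gives this compact space a volume $V\ll N^2$. Let $x_1\in\mathcal Y$ be a point where $|f|$ is maximal. We claim that there is a compact connected symmetric neighbourhood $\Omega$ of $1$ in $\PGL_2(\R)^d$, depending only on $F$, such that
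\begin{enumerate}
\item[(a)] $f$ has no zero on $x_1\Omega^2$;
\item[(b)] $y\mapsto xy$ is injective on $\Omega$ for every $x\in\mathcal Y$.
\end{enumerate}
For (a), there are only finitely many possibilities for the archimedean component of $f$. For each of them fix $\alpha\in C_c^\infty(\PGL_2(\R)^d)$ with $\pi_3(\alpha)f=f$. Then $|f(x_1y)-f(x_1)|\le\|f\|_\infty\|\alpha(y^{-1}\cdot)-\alpha\|_1$, and the last factor is less than $1$ for $y$ near $1$. For (b), a failure of injectivity gives a noncentral $\gamma\in B_3^\times$ such that $\tr(\gamma)^2/\nu(\gamma)-4$ is an algebraic integer with all conjugates small. This integer must vanish, which is impossible in a division algebra.

A maximal order containing $R_3$ is carried into $R_3$ by $\fn$, and all maximal orders are ad\`elically conjugate. So there is an $x_0\in\widehat B_3^\times$ with $\fn\widehat\OO_K\subset x_0\widehat R_3x_0^{-1}$. Let $\fq\nmid\fn$ be a prime, of norm $q$, in the narrow ideal class of the id\`ele $\nu(x_0)\nu(x_1)$. We expand
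\[
(q+1)^{-1}\langle T_\fq\mathbf 1_{x_1\Omega},\mathbf 1_{x_0\Omega}\rangle
\]
spectrally in $L^2(\mathcal Y)$. The one-dimensional representations come from the narrow class characters of order at most two. By (b) and the choice of $\fq$, each contributes $\mathrm{vol}(\Omega)^2/V$. On their orthogonal complement $\|T_\fq\|\le2q^{3/4}$, by the Jacquet--Langlands correspondence and \cite{GJ78}. The expression is thus at least $\mathrm{vol}(\Omega)^2/V-2q^{-1/4}\mathrm{vol}(\Omega)$.

By the prime ideal theorem in narrow classes, we can make this positive with $q\ll N^8$. Then $x_0u\in x_1\Omega^2$ for some $u\in\widehat R_3$ whose reduced norm generates $\fq$. Put $g_3=x_0u$. By (a), $f(g_3)\ne0$.

Since $\fq\widehat R_3\subset u\widehat R_3u^{-1}$, the ideal $\fn\fq\OO_K$ preserves $\Lambda_g$. So $\Lambda_g$ has index at most $(Nq)^8$ in $\OO_K\Lambda_g$. The latter is a sum of four invertible $\OO_K$-modules, and $\mathbf i\in K\otimes\R$. Hence $A_g$ has an isogeny of degree at most $(Nq)^8$ to a product of four abelian varieties with complex multiplication by $\OO_K$. An isogeny of degree $m$ changes $\hF$ by at most $\frac12\log m$, so Lemma \ref{cmfield} concludes the proof.
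\end{proof}

\subsection{The height of the kernel}
All the lines $\underline\omega_{A_g}$ are identified with the line $\underline\omega$ of top degree complex alternating forms on $(W\otimes\R,\mathbf i)$.

\begin{lemma}\label{dictionary}
There is a nonzero $s\in\underline\omega^{\otimes4}$ such that, for every $g\in G(\A_f)$, the element $\Theta(g)^8s$ is one of the $s_m(A_g)$.
\end{lemma}

\begin{proof}
This is the usual translation between ad\`elic and classical theta functions \cite{Wei64}, once the phases are controlled. Regard $W$ as a symplectic space over $\Q$, and use the Schr\"odinger model of a symplectic basis of $\Lambda$. Then $\varphi^0_\infty$ is proportional to $e^{\pi i\,{}^tx\tau x}$, where $\tau$ is the period matrix of $A_1$. The finite part of $\varphi^0$ transforms by signs under $\widehat\Lambda$. It is therefore proportional to the function which defines the theta series of some characteristic $m$.

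The metaplectic $\C^1$-extension has a character which is $z\mapsto z^2$ on $\C^1$ and whose kernel is the double cover. Its pullback to $G(\A_f)$ is trivial on $Z(\A_f)$, and on $\prod_i\widehat B_i^1$ by Lemma \ref{splitting}. The product of these two subgroups contains all squares. So each $\omega(g)$ is a fourth root of unity times an operator from the double cover.

By strong approximation, write the image of $g$ as $\gamma k$, where $\gamma\in\Sp_{2n}(\Q)$ and $k$ is so close to $1$ that it preserves $\widehat\Lambda$ and its lifts to the double cover fix $\varphi^0$ up to sign. Then $\Lambda_g=\gamma\Lambda$. The theta distribution is invariant under $\Sp_{2n}(\Q)$, so we may move $\gamma$ to the infinite place. We obtain
\[
\Theta(g)^8=c\,\det(C\tau+D)^{-4}\,\theta_m(\tau')^8,
\]
with $c\ne0$ independent of $g$. Here $\tau'$ is the period matrix of $A_g$ in the image under $\gamma$ of our basis, and $C\tau+D$ is the factor of automorphy relating $\tau$ to $\tau'$. The normalized coordinates $z'$ of $A_g$ satisfy $\bigwedge dz'_i=\det(C\tau+D)^{-1}\bigwedge dz_i$, and the lemma follows.
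\end{proof}

\begin{lemma}\label{shortvector}
Suppose that $A_g$ is defined over $\overline\Q$, and let $A'$ be a Galois conjugate of it. Then every nonzero $\lambda\in H_1(A',\Z)$ has $|\lambda|\gg N^{-1/d}$.
\end{lemma}

\begin{proof}
Eichler orders $R'_1\subset B_1$ and $R_2'\subset B_2$ of reduced discriminant $\fn$ act on $A'$, compatibly with the Rosati involution. For $b\in B_i$ put $|b|^2=\Tr_{F/\Q}\nu(b)$. Then $|b\lambda|\le|b||\lambda|$.

The lattice $R'_i$ has covolume $\ll N$. Its successive minima thus satisfy $1\le\mu_1\le\dots\le\mu_{4d}$ and $\prod\mu_j\ll N$, whence $\mu_{3d+1}\ll N^{1/d}$. Any $3d+1$ vectors independent over $\Q$ span $B_i$ over $F$. Multiplying them by a fixed basis of $\OO_F$, we find a $\Q$-basis of $B_i$ inside $R_i'$ whose elements have length $\ll N^{1/d}$.

Now $H_1(A',\Q)$ is a module of $F$-dimension $8$ over $B_1\otimes_FB_2\cong M_2(B_3)$. It is simple, because $B_3$ is a division algebra. So the vectors $b_1b_2\lambda$ span it over $\Q$ as $b_1,b_2$ run through our bases. The Riemann form takes a nonzero integer value on some pair $(b_1b_2\lambda,\lambda)$, and hence $1\le|b_1||b_2||\lambda|^2\ll N^{2/d}|\lambda|^2$.
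\end{proof}

Fix $g_3$ as in Proposition \ref{cmpoint}, and let $\mathcal G\subset G(\A_f)$ be the set of elements with third component $g_3$. It is a torsor under $H(\A_f)$, where $H=\{(b_1,b_2,1)\}\subset G$. Since $H(F\otimes\R)$ fixes $\varphi^0_\infty$, the function $\Theta|_{\mathcal G}$ is left invariant under $H(F)$. It therefore takes finitely many values. They are not all zero, by Proposition \ref{kernel}.

\begin{proposition}\label{kernelheight}
The values of $\Theta|_{\mathcal G}$ have algebraic ratios, and $h(\Theta|_{\mathcal G})\le\kappa\log N+O(1)$.
\end{proposition}

\begin{proof}
Fix $g^0\in\mathcal G$ and put $A=A_{g^0}$. For $g\in\mathcal G$, the identity of $W\otimes\R$ is a quasi-isogeny $A\to A_g$. It is defined over $\overline\Q$, and has degree one since both lattices are self-dual. By Lemmas \ref{dictionary} and \ref{thetaconst}(1), the elements $t_g=\Theta(g)^8s$ of $\underline\omega_A^{\otimes4}$ are algebraic.

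They are also integral. Indeed, let $\ell$ be a prime. The group $H$ is isomorphic to an open subset of the quadric $\nu(b_1)=\nu(b_2)$, which has a smooth rational point. So $H$ is rational and satisfies weak approximation. After multiplying $g$ by an element of $H(F)$, which does not change $t_g$, we may assume that $\Lambda_g\otimes\Z_\ell=\Lambda_{g^0}\otimes\Z_\ell$. The quasi-isogeny is then prime to $\ell$ and identifies the integral Hodge lines above $\ell$. By Lemma \ref{thetaconst}(1), $t_g$ is integral above $\ell$.

A quasi-isogeny of degree one preserves the Faltings metric at every embedding $\iota$. So $\|t_g\|_\iota=\|s_m(A_g^\iota)\|$ for some $m$. Lemmas \ref{thetaconst}(2) and \ref{shortvector}, with $2n=8d$, give $\|t_g\|_\iota\ll N^{32}$. By integrality and the definition of the Faltings height,
\[
8\,h(\Theta|_{\mathcal G})=h\big((t_g)_g\big)\le4\hF(A)+\max_{\iota,g}\log\|t_g\|_\iota\le4\hF(A)+32\log N+O(1).
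\]
We conclude by Proposition \ref{cmpoint}.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}
For $(g_1,g_2,g_3)\in\mathcal G$, the first identity of Proposition \ref{kernel} reads
\[
\phi_1(g_1)=c\sum_b\frac1{n_b}\,\Theta(g_1,bg_2,g_3)\,\phi_2(bg_2).
\]
Here $b$ runs through $B_2^1\backslash\widehat B_2^1/(\widehat B^1_2\cap g_2\widehat R_2^\times g_2^{-1})$, and $n_b\ll1$ is the order of a finite subgroup of $B_2^1$. We have divided by $a_1f(g_3)\neq0$. The constant $c$ does not depend on $(g_1,g_2)$, because conjugation by $g_2$ preserves Haar measure on $\widehat B_2^1$. Every $g_1\in\widehat B_1^\times$ occurs, and the sum has $O(N^2)$ terms by \eqref{mass}. Therefore
\[
h(\phi_1)\le h(\phi_2)+h(\Theta|_{\mathcal G})+2\log N+O(1).
\]
The second identity gives the same inequality with $\phi_1$ and $\phi_2$ exchanged. Proposition \ref{kernelheight} completes the proof. \qed

\section{Comparison of monodromy pairings}\label{s5}

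In this section we deduce Theorem \ref{thmA}. For an elliptic curve $E$ and a place with $v(j_E)<0$, put $c_v(E)=-v(j_E)$.

\subsection{Isogenies}
Different Shimura curves may select different curves in the isogeny class of $E$. The following lemma controls the resulting error.

\begin{lemma}\label{isogeny}
Let $E/F$ have multiplicative reduction at $u$, and suppose that $j_E$ lies outside a finite set depending only on $F$. Then $c_u(E')\gg q_u^{-6}c_u(E)$ for every curve $E'$ isogenous to $E$ over $F$.
\end{lemma}

\begin{proof}
Let $m$ be the degree of a cyclic $F$-isogeny $E\to E'$. Tate's uniformization gives $c_u(E')\ge c_u(E)/m$, so it suffices to show that $m\ll q_u^6$.

The field $F$ contains no imaginary quadratic field. By \cite[Theorem 1]{LV14}, there is therefore a finite set of primes $\mathcal P$, depending only on $F$, with the following property. If $\ell\notin\mathcal P$ and $\lambda$ is the character of an $F$-rational $\ell$-isogeny, then $\lambda^{12}=\chi_\ell^6$, where $\chi_\ell$ is the mod $\ell$ cyclotomic character. Enlarge $\mathcal P$ so that it contains the primes up to $37$ and those ramified in $F$.

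For $\ell\in\mathcal P$, the curve $X_0(\ell^6)$ has genus at least two. By Faltings' theorem we may assume that $\ell^6\nmid m$.

Let $\ell\notin\mathcal P$ divide $m$, and consider a place above $\ell$. There $E$ becomes semistable over an extension of ramification index at most $6$. If the reduction were ordinary or multiplicative, $\lambda$ would equal $1$ or $\chi_\ell$ on the inertia group of this extension. Then $\chi_\ell^6$ would be trivial on that group, forcing $\ell-1\le36$. So the reduction is supersingular, and in particular $u\nmid\ell$. At $u$ we have $\lambda(\mathrm{Frob}_u)^2\in\{1,q_u^2\}$, which gives $\ell\mid q_u^6-1$.

Finally, suppose that $\ell^2\mid m$. Then a curve $E''$ isogenous to $E$ has diagonal Galois action on $E''[\ell]$. Inertia above $\ell$ acts tamely, hence through a cyclic group of order dividing $\ell-1$. So, over an extension of $\Q_\ell$ of ramification index $e\le6(\ell-1)$, the curve $E''$ has good supersingular reduction and rational $\ell$-torsion. The $\ell^2-1$ nonzero torsion points lie in the formal group. Their valuations are positive integers with sum $e$, a contradiction. Thus the part of $m$ prime to $\mathcal P$ divides $q_u^6-1$.
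\end{proof}

\subsection{Character groups of Jacobians of Shimura curves}\label{chargroups}
Suppose that $d$ is even. Let $E/F$ be modular, attached to $\pi$, with $j_E$ outside the finite set of Lemma \ref{isogeny}. We use the notation of \S\ref{setting}, and scale each $\phi_D$ to have coprime integer values. Give $\Z[X_D]$ the pairing $\langle x,x'\rangle=e_x\delta_{x,x'}$, for which the Hecke operators are self-adjoint. The $\pi$-eigenline of $\Q[X_D]$ is spanned by
\[
y_D=\sum_xe_x^{-1}\phi_D(x)\,x,\qquad\text{and we put}\qquad\xi(D)=\langle y_D,y_D\rangle=\sum_xe_x^{-1}\phi_D(x)^2 .
\]
By \eqref{mass},
\begin{equation}\label{xiheight}
e^{2h(\phi_D)}\ll\xi(D)\ll N^2e^{2h(\phi_D)} .
\end{equation}

Let $D$ and $D'=D\sqcup\{v,w\}$ be admissible. Consider the quaternion algebra ramified at $D\cup\{w\}$ and at all infinite places but one, and an Eichler order $R$ of reduced discriminant $\fn$ in it. Let $J/F$ be the Jacobian of the Shimura curve of level $\widehat F^\times\widehat R^\times$. It is semistable at $v$ and $w$. For $u\in\{v,w\}$ let $\XX_u(J)$ be the character group of the toric part of its reduction, with Grothendieck's monodromy pairing.

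We use the following standard consequences of the description of the bad fibres by Carayol \cite{Car86} and \v Cerednik--Drinfeld; see \cite[\S1]{Nek12}. At neat level the character groups are also described in \cite[\S5]{Moa24}. The passage to our level is a finite quotient, under which the node $x$ acquires thickness $e_x$.

\begin{enumerate}
\item[(i)] There is a Hecke equivariant isometry of $\XX_v(J)$ onto the group of elements of $\Z[X_{D'}]$ which have degree zero on each fibre of $\nu\colon X_{D'}\to\mathrm{Cl}^+(F)/\mathrm{Cl}^+(F)^2$.
\item[(ii)] There is a Hecke equivariant isometry of $\XX_w(J)$ onto a saturated subgroup of $\Z[X_D]$. Over the unramified quadratic extension $F_w'$ of $F_w$, the reduction of $J$ is a split torus.
\end{enumerate}

\begin{proposition}\label{RT}
We have
\[
c_v(E)\,c_w(E)\ll(q_vq_w)^{10}(\log N)^2\,\frac{\xi(D)}{\xi(D')}.
\]
\end{proposition}

\begin{proof}
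By the Eichler--Shimura relation, the Jacquet--Langlands correspondence and Faltings' isogeny theorem, there is a Hecke equivariant quotient $p\colon J\to E'$ with connected kernel, where $E'$ is isogenous to $E$. Let $p\circ p^\vee$ be multiplication by $\delta$.

For $u\in\{v,w\}$ let $x_u$ generate $\XX_u(E')$, so that $\langle x_u,x_u\rangle=c_u(E')$. The maps $p^*$ and $p_*=(p^\vee)^*$ on character groups are adjoint, and $p_*p^*=\delta$. By multiplicity one, and after adjusting signs, $p^*x_v=t_vy_{D'}$ and $p^*x_w=t_wy_D$ for positive rational numbers $t_v,t_w$. As in \cite{Tak01}, we get $t_v^2\xi(D')=\delta c_v(E')$ and $t_w^2\xi(D)=\delta c_w(E')$. Hence
\begin{equation}\label{ratio}
\frac{\xi(D)}{\xi(D')}=\frac{c_w(E')}{c_v(E')}\cdot\frac{t_v^2}{t_w^2}.
\end{equation}

We first bound $t_v$ from below. By the prime ideal theorem, there is a narrowly principal prime $\fr\nmid\fn$ with $q_\fr\ll\log N$. For $x\in X_{D'}$, the element $z=(q_\fr+1-T_\fr)x$ lies in $\XX_v(J)$ by (i). With $n_\fr=\#E(\OO_F/\fr)$, we have
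\[
t_v\,n_\fr\,\phi_{D'}(x)=\langle p^*x_v,z\rangle=\langle x_v,p_*z\rangle\in c_v(E')\Z .
\]
The values of $\phi_{D'}$ are coprime, so $t_v\ge c_v(E')/n_\fr\gg c_v(E')/\log N$.

We next bound $t_w$ from above, by an argument of Papikian and Rabinoff \cite{PR16}. Write $p^*x_w=k\chi$, with $k\ge1$ and $\chi$ primitive in $\XX_w(J)$. The least common multiple of the $e_x$ is $O(1)$, and it multiplies $y_D$ into $\XX_w(J)$ by (ii). So $t_w\ll k$.

By (ii) we can write $J(\overline F_w)=T(\overline F_w)/L$, where $T$ is the split torus with character group $\XX_w(J)$ and $L\subset T(F_w')$. Similarly $E'(\overline F_w)=\overline F_w^\times/Q^\Z$, and $p$ is induced by $\chi^k$. Let $M=\{a\in\overline F_w^\times:a^k\in Q^\Z\}$. Then $\chi$ maps $(\ker p)(\overline F_w)$ onto $M/\chi(L)$. The first group is divisible, since $\ker p$ is an abelian variety, and the second is finitely generated. So $M=\chi(L)$ is contained in $F_w'$. In particular $F_w'$ contains the $k$-th roots of unity, and $t_w\ll k\ll q_w^2$.

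Substituting these two bounds in \eqref{ratio} gives $c_v(E')c_w(E')\ll q_w^4(\log N)^2\xi(D)/\xi(D')$. Lemma \ref{isogeny} finishes the proof.
\end{proof}

\subsection{Proof of the main theorem}
Put $c(E)=\prod_{v(j_E)<0}c_v(E)$, which depends only on $j_E$. We first show that
\begin{equation}\label{main}
c(E)\ll N_E^\kappa .
\end{equation}

\emph{Step 1: a special case.} Suppose that $F$ and $E$ are as in \S\ref{chargroups}, that $S=\{v:v(j_E)<0\}$ has even cardinality, and that $E$ is multiplicative at each place of $S$. Then $S$ is admissible, and we may assume that it is nonempty. Adding its places two at a time and applying Proposition \ref{RT}, we get
\[
c(E)\le(C\log N)^{|S|}N^{10}\,\frac{\xi(\emptyset)}{\xi(S)},
\]
with $C$ depending only on $F$. At most $d$ places lie above each rational prime, so $N\ge|S|!/d^{|S|}$. Hence $|S|\le(1+o(1))\log N/\log\log N$ as $N\to\infty$, and $(C\log N)^{|S|}\ll N^2$. By \eqref{xiheight} and Theorem \ref{thmC}, $\xi(\emptyset)/\xi(S)\ll N^\kappa$. This proves \eqref{main} in this case.

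\emph{Step 2: reduction to the special case.} Let $F$ and $E$ be arbitrary. Fix distinct primes $a,b\equiv1\bmod8$, unramified in $F$, which are squares modulo each other, and put $F'=F(\sqrt a,\sqrt b)$. This is a totally real field of degree $4d$. In every $\Q_\ell$ one of $a,b,ab$ is a square, so every finite place of $F$ has two or four places above it in $F'$. Thus the set $S'$ of places of $F'$ at which $j_E$ is not integral has even cardinality.

At each place of $S'$ some local quadratic twist of $E$ is multiplicative. A local square class is prescribed by a congruence modulo $4v^2$. So there is a nonzero $\alpha\in\OO_{F'}$, of norm $\ll N_E^8$, such that the twist $\widetilde E$ of $E_{F'}$ by $\alpha$ is multiplicative at all of $S'$. Conductor exponents are at most $2$ away from $6$, and are bounded in terms of $F'$ above $6$. Hence $N_{\widetilde E}\ll N_E^\kappa$. Also $c(E)\le c(\widetilde E)$.

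By \cite[Theorem 5]{FLS15}, all elliptic curves over $F'$ are modular, apart from those with $j$-invariant in a finite set. Add to this set the exceptions of Lemma \ref{isogeny} for $F'$. If $j_E$ is exceptional, then $c(E)\ll1$. Otherwise Step 1 applies to $\widetilde E/F'$. This proves \eqref{main}.

\emph{Step 3: conclusion.} By Tate's algorithm, the Tamagawa number of $E$ at a bad place $v$ and the exponent $v(\Delta_E)$ are both at most $C\max(1,-v(j_E))$, where $C$ depends only on $F$. The product of these constants over the bad places is $\ll N_E$. So \eqref{main} gives Theorem \ref{thmA}. \qed

\begin{proof}[Proof of Corollary \ref{corB}]
The curve $E\colon Y^2=X(X-1)(X-x)$ has good reduction at the places $v\nmid2$ with $m_v(x)=0$, so $N_E\ll\rad(x)^2$. Its $j$-invariant is $2^8(x^2-x+1)^3x^{-2}(1-x)^{-2}$. Thus $-v(j_E)=2m_v(x)-8v(2)$ whenever $m_v(x)>0$. It follows that $\prod_{m_v(x)>0}m_v(x)\ll c(E)$, and we apply \eqref{main}.
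\end{proof}

\end{document}
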